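\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rk}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\CC}{\mathcal C}
\newcommand{\SSS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\title{Global wellposedness and uniform moment estimate for the
two dimensional stochastic Navier--Stokes equation with noise
rougher than space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
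This article concerns the Navier--Stokes equation on the two dimensional
torus, forced by a noise that is white in time and is $\gamma$ derivatives
rougher in space than white noise, for any $\gamma<\frac12$.
We truncate the noise spectrally and subtract from the approximate solution
a stochastic convolution that is advected by the solution itself.
This convolution obeys $L^p$ bounds independent of the advecting field, and
it acts back on the energy of the remainder with sublinear strength.
The resulting a priori estimate is uniform in the truncation and in time.
We deduce that the equation is globally well posed for every initial datum
in $\CC^{-\eta}$, $\eta<1$, and that it has an invariant measure with
stretched exponential tails. The noise is not assumed to be small.
\end{abstract}

\noindent\textbf{AMS subject classifications.} 60H15, 60H17, 35Q30, 35R60.

\section{Introduction}

The subject of this article is the stochastic Navier--Stokes equation
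\begin{equation}\label{sns}
du+\big(Au+B(u,u)\big)dt=dW,\qquad u(0)=u_0,
\end{equation}
for a divergence free, mean zero velocity field on
$\T^2=(\R/2\pi\mathbb Z)^2$. Here $A=-\Delta$,
$B(a,b)=\Pi\dv(a\otimes b)$, and $\Pi$ is the Leray projection.
The noise is
\begin{equation}\label{noise}
W(t,x)=\sum_{k\in\mathbb Z^2\setminus\{0\}}\sigma_k\frac{ik^\perp}{|k|}
e^{ik\cdot x}\beta_k(t),\qquad
\sigma_{-k}=\sigma_k\in\R,\quad |\sigma_k|\le C_\sigma|k|^\gamma,
\end{equation}
where the $\beta_k$ are standard complex Brownian motions, independent
apart from the relation $\beta_{-k}=\overline{\beta_k}$. The constant
$C_\sigma$ is arbitrary, so taking the viscosity equal to one is no
restriction. Space-time white noise is the case $\sigma_k\equiv1$, for which
$\gamma=0$. Forces with a power law spectrum are a standard model of a
randomly stirred fluid \cite{FNS77}. The exponent $\gamma=1$ describes thermal
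fluctuations and is critical for scaling.

When $\gamma<0$, the solution $X$ of the linear equation is a continuous
function, and the energy method applied to $u-X$ gives global solutions
(see e.g.\ \cite{Fla94}). For space-time white noise, Da Prato and Debussche
\cite{DD02} constructed local solutions. They used the invariant Gaussian
enstrophy measure to show that almost every initial datum gives a global one,
and Zhu and Zhu \cite{ZZ17} reached all initial data through the strong Feller
property. Hairer and Rosati \cite{HR24} gave a pathwise proof of global
existence, which does not use the invariant measure and allows an additional,
more regular force. For noise with the regularity of white noise, Hairer and
Zhao \cite{HZ24} obtained bounds uniform in time and an invariant measure with
stretched exponential tails, provided that the noise is sufficiently weak at
high frequencies. For noise that is fractional in time, \cite{FO19} gives
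global solutions on the smooth side of white noise and local ones on the rough
side. We refer to \cite{CG25} for a discussion of global bounds for singular
equations, and to \cite{Ji26} for singular fractional Burgers equations.

The exponent $\gamma=0$ is a barrier for these methods. Large scales sweep
small ones, and the corresponding term $B(u-X,X)$ contributes about
$\|X\|_{L^\infty}^2\|u-X\|_{L^2}^2$ to the energy balance. If $X$ is cut off at
a frequency that is a power of the energy, the prefactor is logarithmic in the
energy for $\gamma=0$. For $\gamma>0$ it is a positive power, and the
differential inequality allows blow-up. There is also no explicit invariant
measure to fall back on. To our knowledge, it has remained open whether the
solution is global for any noise $\sigma_k=|k|^\gamma$ with $\gamma>0$.

We answer this question for all $\gamma<\frac12$. Theorem \ref{tm-well} shows
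that Eq.\ \eqref{sns} has a unique global solution for every
$u_0\in\CC^{-\eta}$, $\frac12<\eta<1$. Theorem \ref{tm-inv} gives stretched
exponential moments uniformly in time, and an invariant measure. For
$\gamma=0$, the second theorem removes the smallness condition of \cite{HZ24}
from the existence of an invariant measure.

Our strategy comes from the work of Cui and Hong \cite{CH19} on the stochastic
Cahn--Hilliard equation with unbounded noise coefficient, which builds on a
decomposition of Cerrai \cite{Cer03}. They write a spectral approximation as
$Y+Z$, where the stochastic convolution $Z$ depends on the solution. An energy
estimate bounds the space-time $L^4$ norm of $Y$ in terms of $Z$, while $Z$ is
bounded by a sublinear power of that norm, so the two estimates close.
The noise in Eq.\ \eqref{sns} is additive, and we introduce the dependence of
$Z$ on the solution deliberately. Each dyadic block of $Z$ is advected by the
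function-valued part $v$ of the velocity. This has three consequences.
\begin{itemize}
\item The blocks satisfy the same $L^p$ bounds as those of $X$, up to an
arbitrarily small loss, however large $v$ is.
\item The sweeping term becomes a commutator, which the viscosity absorbs.
\item If the space-time $L^4$ norm of $v$ is of order $R$, the remaining
stress acting on $Y$ is of order $R^{2\gamma+}$. This is sublinear precisely
when $\gamma<\frac12$.
\end{itemize}

Several other ingredients are borrowed. The expansion around $X$ is that of
\cite{DD02}, carried one step further. A frequency threshold tied to the size
of the solution is used in \cite{GH19,HR24,HZ24}. The commutator identity is of
the type found by Constantin, E and Titi \cite{CET94}. Stochastic objects
adapted to a large background field appear in the work of Bringmann and Cao
\cite{BC24} on the Abelian Higgs model.

Section \ref{sec-pre} fixes the notation and constructs the Gaussian objects.
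Section \ref{sec-pri} contains the a priori estimate for the approximation.
In Section \ref{sec-con} we prove convergence and pass this estimate to the
limit. The main theorems are stated and proved in Section \ref{sec-wel}.

\section{Preliminaries}\label{sec-pre}

Increasing $\gamma$ if necessary, we fix
\[
0<\gamma<\kappa<\tfrac12<\eta<1 .
\]
The constants $c,C>0$, and the constant in $\lesssim$, depend only on these
exponents and on $C_\sigma$, unless stated otherwise. We take the $\beta_k$ to
be two-sided Brownian motions with respect to a filtration
$(\mathcal F_t)_{t\in\R}$, and $u_0$ to be $\mathcal F_0$-measurable.

The torus carries the normalized Lebesgue measure, and $\|\cdot\|$ and
$\<\cdot,\cdot\>$ are the norm and inner product of $L^2$. Our convention for
tensors is that $\dv(a\otimes b)=a\cdot\nabla b$ when $\dv a=0$. We write
$\delta_hf=f(\cdot-h)-f$. For a time interval $I$, set
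\[
\|f\|_{\SSS(I)}=\sup_{t\in I}\|f(t)\|+\|f\|_{L^4(I\times\T^2)} .
\]
Mean zero functions satisfy the Poincar\'e and Ladyzhenskaya inequalities
\begin{equation}\label{lady}
\|f\|\le\|\nabla f\|,\qquad
\|f\|_{L^r}\le C\|f\|^{2/r}\|\nabla f\|^{1-2/r},\quad 2\le r\le4 .
\end{equation}

Let $\psi$ be a smooth radial function with $\psi(\xi)=1$ for $|\xi|\le1$ and
$\psi(\xi)=0$ for $|\xi|\ge2$. For $\lambda>0$, let $P_\lambda$ be the Fourier
multiplier $\psi(k/\lambda)$, and let $P_{>\lambda}=I-P_\lambda$. The letters
$J,L,N,R$ denote elements of $\{1,2,4,\dots\}$. Put $\Delta_1=P_1$ and
$\Delta_N=P_N-P_{N/2}$ for $N\ge2$. The space $\CC^\alpha$ is the closure of the
smooth functions under the norm $\sup_NN^\alpha\|\Delta_Nf\|_{L^\infty}$.
The state space $E$ consists of the divergence free, mean zero fields in
$\CC^{-\eta}$. We use the following standard estimates
\cite[Chapter 2]{BCD11}, in which $1\le s\le r\le\infty$:
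\begin{align}
\|P_Nf\|_{L^r}&\le CN^{2/s-2/r}\|f\|_{L^s},\label{bern}\\
\|e^{-tA}\Pi\dv\Delta_Nf\|_{L^r}&\le CNe^{-cN^2t}\|\Delta_Nf\|_{L^r},\label{heat}\\
\|fg\|_{\CC^{-\kappa}}&\le C\|f\|_{\CC^{1/2}}\|g\|_{\CC^{-\kappa}}.\label{prod}
\end{align}
By \eqref{heat} and Young's inequality in time, for $I=[0,\tau]$,
\begin{equation}\label{duh}
\Big\|\Delta_N\int_0^te^{-(t-s)A}\Pi\dv f(s)\,ds\Big\|_{\SSS(I)}
\le CN^{-1}\|\Delta_Nf\|_{\SSS(I)} .
\end{equation}

Let $W^n$ be the part of the sum \eqref{noise} with $|k|\le n$. Define the
stationary processes
\begin{gather*}
X^n(t)=\int_{-\infty}^te^{-(t-s)A}dW^n(s),\qquad
\XX^n=X^n\otimes X^n-\E[X^n\otimes X^n],\\
Q^n(t)=-\int_0^\infty e^{-rA}\Pi\dv\XX^n(t-r)\,dr,\qquad H^n=X^n+Q^n,\\
G^n=Q^n\otimes X^n+X^n\otimes Q^n+Q^n\otimes Q^n .
\end{gather*}
The expectation in $\XX^n$ is a constant matrix. Hence
$\Pi\dv\XX^n=B(X^n,X^n)$.

\begin{lm}\label{lm-gauss}
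Almost surely, $(X^n,\XX^n,Q^n,G^n)$ converges in
$\CC^{-\kappa}\times\CC^{-2\kappa}\times\CC^{1-2\kappa}\times\CC^{-\kappa}$,
locally uniformly in time, to a continuous limit $(X,\XX,Q,G)$. For
$n\in\mathbb N\cup\{\infty\}$, let $\Lambda^n_t$ be one plus the supremum over
$[t,t+1]$ of the norm of this quadruple. Then
\[
\sup_{n,t}\|\Lambda^n_t\|_{L^p(\Omega)}\le Cp^2,\qquad p\ge2 .
\]
\end{lm}

\begin{proof}
We follow the usual scheme \cite{MWX17}. Fix $g\in(\gamma,\kappa)$. For
$j=1,2,3$, let $U^j$ be a finite linear combination of time shifts of the
fields $X^n$, with
\begin{equation}\label{adm}
\E|\widehat U^j(t,k)|^2\le a_j^2|k|^{2g-2}.
\end{equation}
Put $\XX^{12}=U^1\otimes U^2-\E[U^1\otimes U^2]$, and define $Q^{12}$ from
$\XX^{12}$ as above. All sums below run over $l\ne0,k$, and
$\<k\>=1+|k|$. Wick's formula and Minkowski's inequality give
\[
\E|\widehat\XX^{12}(t,k)|^2\lesssim a_1^2a_2^2\sum_l|l|^{2g-2}|k-l|^{2g-2}
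\lesssim a_1^2a_2^2\<k\>^{4g-2},\qquad
\E|\widehat Q^{12}(t,k)|^2\lesssim a_1^2a_2^2\<k\>^{4g-4}.
\]
The $k$th Fourier coefficient of $Q^{12}\otimes U^3$ has one component in the
third Wiener chaos and one in the first. The latter arises from contracting
$U^3$ with $U^1$ or $U^2$, and it vanishes for $k=0$. Their $L^2(\Omega)$ norms
are at most $Ca_1a_2a_3$ times
\[
\Big(\sum_l|l|^{4g-4}|k-l|^{2g-2}\Big)^{1/2}
\qquad\text{and}\qquad
|k|^{g-1}\sum_l|l|^{2g-2}|k-l|^{-1},
\]
respectively. Since $g<\frac12$, both are $\lesssim\<k\>^{g-1}$.

All these fields are homogeneous in space, so distinct Fourier coefficients
are uncorrelated. The pointwise second moments of the $N$th blocks of $U^1$,
$\XX^{12}$, $Q^{12}$ and $Q^{12}\otimes U^3$ are therefore of order $N^{2g}$,
$N^{4g}$, $N^{4g-2}$ and $N^{2g}$. Hypercontractivity and \eqref{bern} then bound
every $L^q(\Omega)$ norm of these fields, in the four spaces of the statement,
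by $C_q$ times the product of the $a_j$ involved.

Let $\lambda=g-\gamma$. Condition \eqref{adm} holds for $X^n$ with
$a_j\lesssim1$, for $X^n(\cdot+h)-X^n$ with $a_j\lesssim|h|^{\lambda/2}$, and for
$X^m-X^n$, $m>n$, with $a_j\lesssim n^{-\lambda}$. By multilinearity, a time
increment of the difference between levels $m$ and $n$ has $L^q(\Omega)$ norm
at most
$C_q\min(|h|^{\lambda/2},n^{-\lambda})\le C_q|h|^{\lambda/4}n^{-\lambda/2}$.
Kolmogorov's criterion gives uniform moment bounds and convergence at rate
$n^{-\lambda/2}$ in every $L^q(\Omega)$, locally uniformly in time. Almost sure
convergence follows from the Borel--Cantelli lemma. The term $Q^n\otimes Q^n$
is a product of H\"older continuous functions. Finally, a Banach space valued
Gaussian polynomial $F$ of degree at most four satisfies
$\|F\|_{L^p(\Omega)}\le Cp^2\|F\|_{L^2(\Omega)}$ \cite{Bor84}. This gives the
stated growth in $p$.
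\end{proof}

Put $H=X+Q$. Substituting $u=H+v$ in Eq.\ \eqref{sns} leads to
\begin{equation}\label{eq-v}
\partial_tv+Av+\Pi\dv\big(v\otimes v+v\otimes H+H\otimes v+G\big)=0,
\qquad v(0)=u_0-H(0).
\end{equation}
Let $\mathcal X_T$ be the space of $v\in C([0,T];E)\cap C((0,T];\CC^{1/2})$ with
\[
\|v\|_{\mathcal X_T}=\sup_{0<t\le T}\Big(\|v(t)\|_{\CC^{-\eta}}
+t^{\frac\eta2}\|v(t)\|_{L^\infty}
+t^{\frac\eta2+\frac14}\|v(t)\|_{\CC^{1/2}}\Big)<\infty .
\]
As in \cite{DD02}, we call $u=H+v$ a \emph{solution} of Eq.\ \eqref{sns} on
$[0,T]$ if $v\in\mathcal X_T$ is a mild solution of Eq.\ \eqref{eq-v}.

The spectral approximation is the solution of
\begin{equation}\label{app}
du^n+\big(Au^n+B(u^n,u^n)\big)dt=dW^n,\qquad u^n(0)=u_0 .
\end{equation}
The process $v^n=u^n-H^n$ solves Eq.\ \eqref{eq-v} with $(H^n,G^n)$ in place of
$(H,G)$. It exists for a short time by Lemma \ref{lm-loc} below, whose proof
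does not use Section \ref{sec-pri}. It is bounded at positive times, so the
classical theory for smooth noise \cite[Chapter 2]{KS12} continues it for all
time. It is adapted and belongs to
$C((0,\infty);\CC^{1/2})\cap L^2_{\rm loc}((0,\infty);H^1)$.

\section{A priori estimate of the spectral approximation}\label{sec-pri}

In this section $n$ is fixed and omitted from the notation. No constant
depends on it. We work on an interval $[t_0,t_0+1]$ with $t_0>0$, which we
relabel $[0,1]$.

Let $W_N$ and $X_N$ be the parts of $W$ and $X$ with frequencies
$N\le|k|<2N$. Only finitely many of them are nonzero. Define
\[
\chi_N=P_{2N}-P_{N/2},\qquad K_N=\Pi\chi_N,\qquad
A_N=A+\frac{c_0}{p}N^2P_{N/4},
\]
where $p\ge4$ is an even integer and $c_0$ is given by the next lemma. The
symbol of $\chi_N$ equals one for $N\le|k|\le2N$ and vanishes for
$|k|\le N/2$. Hence
\begin{equation}\label{alg}
K_NW_N=W_N,\qquad K_NX_N=X_N,\qquad K_NA_N=AK_N .
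\end{equation}
Advection can move a block to low frequencies, where $A$ damps it weakly.
The second term of $A_N$ restores the damping there, and by \eqref{alg} it
disappears once $K_N$ is applied.

\begin{lm}\label{lm-coer}
There is $c_0>0$ such that, for all $N$, all even $p\ge4$ and all real
$f\in H^2$,
\[
\<A_Nf,f^{p-1}\>\ge\frac{c_0}{p}N^2\|f\|_{L^p}^p .
\]
\end{lm}

\begin{proof}
The operator $P_{N/4}$ is convolution with an even kernel $s$ on $\R^2$, with
$\int s=1$ and $\int|s(h)||h|^2dh\le CN^{-2}$. Therefore
\[
\<P_{N/4}f,f^{p-1}\>=\|f\|_{L^p}^p
-\frac12\int_{\R^2}s(h)\<\delta_hf,\delta_h(f^{p-1})\>\,dh .
\]
Let $\Gamma(a)=|a|^{p/2-1}a$. For real $a,b$ we have
\[
0\le(a-b)(a^{p-1}-b^{p-1})\le2\big(\Gamma(a)-\Gamma(b)\big)^2 .
\]
For $ab\ge0$ this holds with constant one, by the inequality of arithmetic and
geometric means. For $ab<0$ the middle term is at most $2(a^p+b^p)$. It follows
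that
\[
|\<\delta_hf,\delta_h(f^{p-1})\>|\le2|h|^2\|\nabla\Gamma(f)\|^2
=\frac{p^2|h|^2}{2(p-1)}\<Af,f^{p-1}\> .
\]
Thus $\<P_{N/4}f,f^{p-1}\>\ge\|f\|_{L^p}^p-C_0pN^{-2}\<Af,f^{p-1}\>$ with an
absolute constant $C_0$. Take $c_0=1/C_0$.
\end{proof}

We can now estimate the advected stochastic convolution. Its equation is posed
componentwise, without pressure.

\begin{lm}\label{lm-zeta}
Let $b$ be an adapted, divergence free field with paths in
$C([0,1]\times\T^2)$, and let $\zeta$ solve
\begin{equation}\label{eq-zeta}
d\zeta+\big(A_N\zeta+b\cdot\nabla\zeta\big)dt=dW_N,\qquad\zeta(0)=X_N(0).
\end{equation}
Then, with $C$ independent of $b$, $N$ and $p$,
\[
\Big\|\sup_{t\in[0,1]}\|\zeta(t)\|_{L^p}\Big\|_{L^p(\Omega)}
\le CpN^{\gamma+2/p}.
\]
\end{lm}

\begin{proof}
The difference $\zeta-W_N$ solves a linear parabolic equation with bounded
coefficients and a bounded source. So $\zeta$ exists, is unique and adapted,
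and has paths in $C([0,1]\times\T^2)\cap L^2(0,1;H^2)$. Let $f$ be a component
of $\zeta$, and let $\varphi=\|f\|_{L^p}^p$. We have
$\<b\cdot\nabla f,f^{p-1}\>=0$ and
$\sum_{N\le|k|<2N}\sigma_k^2\lesssim N^{2+2\gamma}$. By It\^o's formula and
Lemma \ref{lm-coer},
\[
d\varphi\le\big(-c_0N^2\varphi+Cp^2N^{2+2\gamma}\varphi^{1-2/p}\big)dt+dm,
\qquad d\<m\>\le Cp^2N^{2+2\gamma}\varphi^{2-2/p}dt,
\]
where $m$ is a continuous local martingale. Put $a=(C_1pN^\gamma)^p$, so that
$p^2N^{2\gamma}\varphi^{1-2/p}\le C_1^{-2}(a+\varphi)$. The Gaussian field
$X_N(0)$ has pointwise variance $\lesssim N^{2\gamma}$. For $C_1$ large we
therefore have $\E\varphi(0)\le a$ and
\[
d\varphi\le\tfrac12c_0N^2(a-\varphi)\,dt+dm,\qquad
d\<m\>\le CN^2\varphi\,(a+\varphi)\,dt .
\]
Stop at the first time $\varphi$ exceeds a given level, or at time $1$. Up to
that time, the first inequality gives $\E\int\varphi\,dt\le Ca$. Davis'
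inequality then gives
\[
\E\sup\varphi\le CN^2a
+C\E\Big(\sup\varphi\cdot N^2\int(a+\varphi)\,dt\Big)^{1/2}
\le CN^2a+\tfrac12\E\sup\varphi .
\]
Absorb the last term, send the level to infinity, and take $p$th roots.
\end{proof}

For a divergence free field $Y$, define
\[
\mathsf C_N(Y,\zeta)=B(Y,K_N\zeta)-K_N(Y\cdot\nabla\zeta).
\]
This is what remains of the sweeping term after the convolution has been
advected. The next estimate involves $Y$ only through its gradient.

\begin{lm}\label{lm-comm}
Let $Y\in H^1$ be divergence free, and let $\zeta\in H^2$. Then, uniformly in
$p\ge4$,
\[
|\<\mathsf C_N(Y,\zeta),Y\>|\le CN^{-1+2/p}\|\zeta\|_{L^p}\|\nabla Y\|^2 .
\]
\end{lm}

\begin{proof}
The operator $K_N$ is self-adjoint. It is convolution with
$k_N=N^2k_1(N\cdot)$, where $k_1$ is a matrix valued Schwartz function on
$\R^2$. Integration by parts gives
\[
\<\mathsf C_N(Y,\zeta),Y\>
=-\<\zeta,\;K_N(Y\cdot\nabla Y)-Y\cdot\nabla K_NY\> .
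\]
With summation over $j$, the second entry equals
\[
\int_{\R^2}\partial_jk_N(h)\,\delta_hY_j(x)\,Y(x-h)\,dh
=\int_{\R^2}\partial_jk_N(h)\,\delta_hY_j(x)\,\delta_hY(x)\,dh,
\]
because $\int\partial_jk_N(h)\delta_hY_j\,dh=k_N*\dv Y=0$. Let $p'$ be the
exponent conjugate to $p$. By \eqref{lady} applied to $\delta_hY$,
\[
\|\delta_hY\|_{L^{2p'}}^2\le C|h|^{2-2/p}\|\nabla Y\|^2 .
\]
Since $\int|\nabla k_N(h)||h|^{2-2/p}dh\le CN^{-1+2/p}$, H\"older's inequality
finishes the proof.
\end{proof}

We now set up the decomposition. It depends on a large deterministic dyadic
number $R$, which serves both as the size of the solution and as a frequency
threshold. Put
\[
\delta=\frac{1-2\kappa}{8},\qquad\theta=\frac\delta3 .
\]
Let $p$ be the smallest even integer with $p\ge R^\theta$, and let $L$ be the
largest dyadic number with $L\le R^{1/4}$. Let $\zeta_N$ solve
Eq.\ \eqref{eq-zeta} with $b=v$. For $b=0$ the solution is $X_N$. Define
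\[
\Xi=\Lambda^n_{t_0}+\sup_NN^{2/p-\kappa}\sup_{t\in[0,1]}
\big(\|\zeta_N(t)\|_{L^p}+\|X_N(t)\|_{L^p}\big).
\]
For large $R$ we have $(\kappa-\gamma)p\ge5$. Summing the $p$th moments from
Lemma \ref{lm-zeta} over $N$ and using Lemma \ref{lm-gauss}, we obtain
$\|\Xi\|_{L^p(\Omega)}\le Cp^2$. Consequently, for large $R$,
\begin{equation}\label{xi}
\PP(\Xi>R^\delta)\le(Cp^2R^{-\delta})^p\le\tfrac12\exp(-R^\theta).
\end{equation}

Let $Z=\sum_{N\ge L}K_N\zeta_N$. By \eqref{alg},
\begin{equation}\label{eq-z}
dZ+\Big(AZ+\sum_{N\ge L}K_N(v\cdot\nabla\zeta_N)\Big)dt=\sum_{N\ge L}dW_N .
\end{equation}
For a vector field $f$, define the tensor
\[
\TT(f)=G+f\otimes H+H\otimes f-\sum_{N\ge L}\chi_N(f\otimes\zeta_N).
\]
Let $w$ solve the linear equation
\begin{equation}\label{eq-w}
\partial_tw+Aw=-P_{>R}\Pi\dv\TT(\rho),\qquad w(0)=0,\qquad
\text{where }\ \rho=Z-X-P_RQ+w .
\end{equation}
Since $n$ is finite, $\TT$ is an affine map on $C(\T^2)$, bounded uniformly in
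time. So Eq.\ \eqref{eq-w} has a unique mild solution in $C([0,1]\times\T^2)$.
It is adapted, belongs to $L^2(0,1;H^1)$, and satisfies
$\sup_NN\|\Delta_Nw\|_{L^\infty([0,1]\times\T^2)}<\infty$. Finally, put
$Y=v-\rho$. All of $Y,Z,w,\rho$ are divergence free with mean zero, and
\[
u-Y=Z+P_{>R}Q+w=H+\rho .
\]
Using both expressions for $u-Y$, we find
\begin{align*}
B(u,u)&=B(u,Y)+B(Y,u-Y)+B(u-Y,u-Y)\\
&=B(u,Y)+B(Y,Z)+B(Y,P_{>R}Q+w)\\
&\quad+\Pi\dv\big(\XX+G+\rho\otimes H+H\otimes\rho+\rho\otimes\rho\big).
\end{align*}
From Eq.\ \eqref{app} we subtract Eqs.\ \eqref{eq-z} and \eqref{eq-w}, and the
equation $(\partial_t+A)P_{>R}Q=-P_{>R}\Pi\dv\XX$. Writing $v=Y+\rho$ in
Eq.\ \eqref{eq-z}, we arrive at
\begin{equation}\label{eq-y}
dY+\Big(AY+B(u,Y)+\sum_{N\ge L}\mathsf C_N(Y,\zeta_N)+\Pi\dv F\Big)dt
=\sum_{N<L}dW_N,
\end{equation}
with the stress
\[
F=Y\otimes(P_{>R}Q+w)+\rho\otimes\rho+P_R\big(\XX+\TT(\rho)\big).
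\]

By \eqref{lady}, we can fix an absolute constant $C_*>2$ such that, for mean
zero $f$ and $\tau\le1$,
\begin{equation}\label{cstar}
\sup_{[0,\tau]}\|f\|^2\le2R^2,\quad\int_0^\tau\|\nabla f\|^2dt\le2R^2
\quad\Longrightarrow\quad\|f\|_{\SSS([0,\tau])}\le(C_*-2)R .
\end{equation}
The next lemma shows that $\rho$ and $F$ are sublinear in the size of $v$.

\begin{lm}\label{lm-sub}
Let $R$ be sufficiently large, $\tau\in(0,1]$ and $\SSS=\SSS([0,\tau])$. If
$\Xi\le R^\delta$ and $\|v\|_\SSS\le C_*R$, then
\[
\|\rho\|_\SSS\le C\Xi R^\kappa,\qquad
\|F\|_{L^2([0,\tau]\times\T^2)}\le C\Xi^2R^{2\kappa}.
\]
\end{lm}

\begin{proof}
Introduce the norm
\[
\tn f=\|f\|_\SSS+\sup_N(N/R)^{1/2}\|\Delta_Nf\|_\SSS .
\]
By \eqref{bern} and H\"older's inequality,
\begin{equation}\label{zb}
\|K_N\zeta_N\|_{L^\infty}+\|X_N\|_{L^\infty}\lesssim\Xi N^\kappa,\qquad
\|\chi_N(f\otimes\zeta_N)\|_\SSS\lesssim\Xi N^\kappa\|f\|_\SSS .
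\end{equation}

\emph{Step 1: the difference $Z-X$.}
The field $D_N=K_N\zeta_N-X_N$ has frequencies in $[N/2,4N]$ and satisfies
\[
(\partial_t+A)D_N=-\Pi\dv\chi_N(v\otimes\zeta_N),\qquad D_N(0)=0 .
\]
We can bound it directly by the first estimate in \eqref{zb}, or through this
equation by \eqref{duh} and the second estimate. Hence
\[
\|D_N\|_\SSS\lesssim\Xi\min\big(N^\kappa,RN^{\kappa-1}\big).
\]
The two bounds agree at $N=R$. Since $0<\kappa<\frac12$, it follows that
$\tn{\sum_{N\ge L}D_N}\lesssim\Xi R^\kappa$. The fields $\sum_{N<L}X_N$ and
$P_RQ$ have frequencies at most $2R$ and supremum norms
$\lesssim\Xi R^\kappa$. Therefore
\begin{equation}\label{rho0}
\tn{Z-X-P_RQ}\lesssim\Xi R^\kappa .
\end{equation}

\emph{Step 2: the tensor $\TT$.} Let $N\ge R$, and write
\[
P_N(f\otimes H)=P_N(f\otimes P_{8N}H)
+\sum_{J>8N}P_N\big((P_{4J}-P_{J/8})f\otimes\Delta_JH\big).
\]
The $\SSS$ norm of the first term is $\lesssim\Xi N^\kappa\|f\|_\SSS$. That of
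the sum is
\[
\lesssim\Xi\sum_{J>8N}(R/J)^{1/2}J^\kappa\tn f\lesssim\Xi N^\kappa\tn f .
\]
The same holds for $H\otimes f$. We also have
$\|P_NG\|_{L^\infty}\lesssim\Xi N^\kappa$, and $P_N\chi_J=0$ for $J\ge4N$.
Together with \eqref{zb}, this gives
\begin{equation}\label{tb}
\|P_N\TT(f)\|_\SSS\lesssim\Xi N^\kappa\big(1+\tn f\big),\qquad N\ge R .
\end{equation}

\emph{Step 3: the corrector $w$.} We have $\Delta_Nw=0$ for $N<R$. For $N\ge R$,
\eqref{duh} and \eqref{tb} give
$\|\Delta_Nw\|_\SSS\lesssim\Xi N^{\kappa-1}(1+\tn\rho)$. By \eqref{rho0},
\[
\tn w\lesssim\Xi R^{\kappa-1}\big(1+\tn\rho\big)
\lesssim\Xi R^{\kappa-1}\big(\Xi R^\kappa+\tn w\big).
\]
The norm $\tn w$ is finite, and $\Xi R^{\kappa-1}\le R^{\delta+\kappa-1}$ is
small for large $R$. Hence
\[
\tn w\lesssim\Xi^2R^{2\kappa-1},\qquad\tn\rho\lesssim\Xi R^\kappa .
\]

\emph{Step 4: the stress.} We now know that
$\|Y\|_\SSS\le\|v\|_\SSS+\|\rho\|_\SSS\lesssim R$. Moreover,
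$\|P_{>R}Q\|_{L^\infty}\lesssim\Xi R^{2\kappa-1}$ and
$\|P_R\XX\|_{L^\infty}\lesssim\Xi R^{2\kappa}$. We estimate the first two terms
of $F$ by H\"older's inequality in $L^4([0,\tau]\times\T^2)$, and the last by
\eqref{tb}. This gives
\[
\|F\|_{L^2([0,\tau]\times\T^2)}\lesssim R\cdot\Xi^2R^{2\kappa-1}
+(\Xi R^\kappa)^2+\Xi R^{2\kappa}+\Xi R^\kappa\cdot\Xi R^\kappa
\lesssim\Xi^2R^{2\kappa}.\qedhere
\]
\end{proof}

We can now close the energy estimate. In the statement we restore the original
notation.

\begin{prop}\label{prop-pri}
There is $R_0$, independent of $n$, $t_0$ and $u_0$, with the following
property. For every $t_0>0$ and every dyadic $R\ge R_0$, outside an event of
probability at most $\exp(-R^\theta)$, the bound $\|v^n(t_0)\|\le R$ implies
\[
\|v^n\|_{\SSS([t_0,t_0+1])}\le C_*R,\qquad\|v^n(t_0+1)\|\le0.48\,R .
\]
\end{prop}

\begin{proof}
We return to the notation of this section. The process $Y$ has paths in
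$C([0,1];L^2)\cap L^2(0,1;H^1)$, and its drift lies in $L^2(0,1;H^{-1})$. Since
$\<B(u,Y),Y\>=0$, It\^o's formula applied to Eq.\ \eqref{eq-y} gives
\[
d\|Y\|^2+2\|\nabla Y\|^2dt
=\Big(2\<F,\nabla Y\>-2\sum_{N\ge L}\<\mathsf C_N(Y,\zeta_N),Y\>+q_L\Big)dt+dm .
\]
Here $q_L=\sum_{|k|<L,\,|k|\le n}\sigma_k^2\lesssim L^3\le R^{3/4}$ and
$dm=2\sum_{N<L}\<Y,dW_N\>$, with $m(0)=0$.

Let $\varsigma=1\wedge\inf\{t:\|Y(t)\|\ge2C_*R\}$. Then
$\<m\>(\varsigma)\lesssim R^{11/4}$. By the exponential martingale inequality,
for large $R$,
\[
\PP\Big(\sup_{t\le\varsigma}|m(t)|>R^{7/4}\Big)\le2\exp(-cR^{3/4})
\le\tfrac12\exp(-R^\theta).
\]
We discard this event and the one in \eqref{xi}. The rest of the argument is
pathwise, and each $o(\cdot)$ below denotes a deterministic bound as
$R\to\infty$.

Assume that $\|v(0)\|\le R$, and let
\[
\tau=\sup\{t\le1:\|v\|_{\SSS([0,t])}\le C_*R\}.
\]
The norm in this definition is continuous in $t$, so $\tau>0$. Since
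$2\kappa+2\delta=1-6\delta<1$, Lemma \ref{lm-sub} gives
\[
\|\rho\|_{\SSS([0,\tau])}=o(R),\qquad\int_0^\tau\|F\|^2dt=o(R^2).
\]
In particular $\tau\le\varsigma$ and $\|Y(0)\|\le R+o(R)$. By Lemma
\ref{lm-comm}, and since $\delta<\frac18$,
\[
2\sum_{N\ge L}|\<\mathsf C_N(Y,\zeta_N),Y\>|
\le C\Xi L^{\kappa-1}\|\nabla Y\|^2
\le CR^{\delta-1/8}\|\nabla Y\|^2\le\tfrac14\|\nabla Y\|^2 .
\]
Also $2\<F,\nabla Y\>\le\frac14\|\nabla Y\|^2+4\|F\|^2$. Put
\[
\Phi(t)=\int_0^t(4\|F\|^2+q_L)\,ds+m(t),\qquad\text{so that}\qquad
\sup_{[0,\tau]}|\Phi|=o(R^2).
\]
The function $\|Y\|^2-\Phi$ is absolutely continuous, and
\begin{equation}\label{en}
\frac d{dt}\big(\|Y\|^2-\Phi\big)+\frac32\|\nabla Y\|^2\le0 .
\end{equation}
Integrating \eqref{en}, we see that $Y$ satisfies the hypotheses in
\eqref{cstar} on $[0,\tau]$. Hence
\[
\|v\|_{\SSS([0,\tau])}\le(C_*-2)R+o(R)<C_*R,
\]
and continuity forces $\tau=1$. Finally, \eqref{en} and the Poincar\'e
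inequality give
\[
\|Y(1)\|^2\le e^{-3/2}\|Y(0)\|^2+2\sup_{[0,1]}|\Phi| .
\]
Thus $\|v(1)\|\le e^{-3/4}R+o(R)$, and $e^{-3/4}<0.48$.
\end{proof}

\section{Convergence analysis of the spectral approximation}\label{sec-con}

The norm controlled in Proposition \ref{prop-pri} is critical for scaling. We
therefore need a continuation criterion of Serrin type in addition to the local
theory. The next lemma is deterministic.

\begin{lm}\label{lm-loc}
Let $H,G\in C([0,\infty);\CC^{-\kappa})$ and $v(0)\in E$. Then
Eq.\ \eqref{eq-v} has a unique maximal mild solution $v$, which belongs to
$\mathcal X_T$ for all $T<T^*$, where $T^*\in(0,\infty]$. It has the following
properties.
\begin{enumerate}
\item[(i)] Let $D=1+\|v(0)\|_{\CC^{-\eta}}
+\sup_{[0,1]}(\|H\|_{\CC^{-\kappa}}+\|G\|_{\CC^{-\kappa}})$. There is
$\ell>0$ such that $T_0=cD^{-\ell}$ satisfies $T_0<T^*$ and
$\|v\|_{\mathcal X_{T_0}}\le CD$.
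\item[(ii)] Let $T<T^*$. If a sequence of data converges to $(v(0),H,G)$ in
$E\times C([0,T];\CC^{-\kappa})^2$, then the corresponding solutions eventually
exist on $[0,T]$, and they converge to $v$ in $\mathcal X_T$.
\item[(iii)] If $T^*<\infty$, then $v\notin L^4((t_0,T^*)\times\T^2)$ for every
$t_0\in(0,T^*)$.
\end{enumerate}
\end{lm}

\begin{proof}
Let $\mathcal Y^\alpha=\CC^\alpha$ for $\alpha\in\{-\eta,\frac12\}$, and let
$\mathcal Y^0=L^\infty$. For these three values of $\alpha$, \eqref{heat} gives
\[
\|e^{-tA}\Pi\dv f\|_{\mathcal Y^\alpha}\lesssim
\min\Big(t^{-\frac{1+\alpha}2}\|f\|_{L^\infty},\;
t^{-\frac{1+\alpha+\kappa}2}\|f\|_{\CC^{-\kappa}}\Big).
\]
By \eqref{prod}, for $s\le T\le1$,
\[
\|v\otimes v(s)\|_{L^\infty}\lesssim s^{-\eta}\|v\|_{\mathcal X_T}^2,\qquad
\|v\otimes H(s)\|_{\CC^{-\kappa}}\lesssim
s^{-\frac\eta2-\frac14}D\|v\|_{\mathcal X_T}.
\]
All these singularities are integrable. With
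$\varepsilon=\min(\frac{1-\eta}2,\frac14-\frac\kappa2)$, the Duhamel term of
Eq.\ \eqref{eq-v} therefore has $\mathcal X_T$ norm at most
\[
CT^\varepsilon\big(\|v\|_{\mathcal X_T}^2+D\|v\|_{\mathcal X_T}+D\big).
\]
The same bilinear estimates apply to differences, and
$\|e^{-tA}v(0)\|_{\mathcal X_T}\lesssim D$. The contraction principle gives
existence, uniqueness and (i) with $\ell=1/\varepsilon$. It also gives Lipschitz
dependence on the data on $[0,T_0]$. Iterating on finitely many overlapping
intervals proves (ii). By (i), $\|v(t)\|_{\CC^{-\eta}}$ is unbounded as
$t\uparrow T^*$ if $T^*<\infty$.

For (iii), note that
$\|\delta_h(v\otimes v)\|_{L^4}\lesssim\|v\|_{L^4}\|\delta_hv\|_{L^\infty}$.
Together with \eqref{bern}, this gives
\[
\|\Delta_N(v\otimes v)\|_{L^\infty}
\lesssim N^{1/2}\|\Delta_N(v\otimes v)\|_{L^4}
\lesssim\|v\|_{L^4}\|v\|_{\CC^{1/2}} .
\]
For $0<t_1<t<T^*$, let $M(t)=\sup_{[t_1,t]}\|v\|_{\CC^{1/2}}$. We use
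\eqref{heat} and the bound
$\|Ne^{-cN^2s}\|_{L^{4/3}(0,\infty)}\lesssim N^{-1/2}$ in the mild formulation
started at $t_1$. For $T^*-t_1\le1$, we obtain
\[
M(t)\le C\|v(t_1)\|_{\CC^{1/2}}+C\|v\|_{L^4((t_1,T^*)\times\T^2)}M(t)
+C'(T^*-t_1)^{\frac14-\frac\kappa2}\big(1+M(t)\big),
\]
where $C'$ depends on the norms of $H$ and $G$ on $[0,T^*]$. If
$v\in L^4((t_0,T^*)\times\T^2)$, we can choose $t_1$ so close to $T^*$ that both
terms containing $M(t)$ are absorbed. Then $M$ is bounded up to $T^*$, which is
a contradiction.
\end{proof}

From now on, $v$ is the maximal solution of Eq.\ \eqref{eq-v} with the limiting
objects of Lemma \ref{lm-gauss}. By that lemma and Lemma \ref{lm-loc}(ii),
almost surely,
\begin{equation}\label{conv}
v^n\to v\quad\text{in }\mathcal X_T\quad\text{for every }T<T^* .
\end{equation}

\begin{prop}\label{prop-lim}
Let $t_0>0$, and let $R\ge R_0$ be dyadic. Outside an event of probability at
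most $\exp(-R^\theta)$, the conditions $T^*>t_0$ and $\|v(t_0)\|<R$ imply
\[
T^*>t_0+1,\qquad\|v\|_{\SSS([t_0,t_0+1])}\le C_*R,\qquad\|v(t_0+1)\|<R/2 .
\]
\end{prop}

\begin{proof}
Let $\mathcal B_n$ be the exceptional event of Proposition \ref{prop-pri}. By
Fatou's lemma, $\PP(\liminf_n\mathcal B_n)\le\exp(-R^\theta)$. Take a sample
point outside $\liminf_n\mathcal B_n$ for which \eqref{conv} holds, $T^*>t_0$
and $\|v(t_0)\|<R$. Then $\|v^n(t_0)\|\le R$ for large $n$, so the conclusion
of Proposition \ref{prop-pri} holds for infinitely many $n$. By \eqref{conv},
\[
\|v\|_{\SSS([t_0,t])}\le C_*R\qquad\text{for all }t\in(t_0,T^*\wedge(t_0+1)).
\]
Lemma \ref{lm-loc}(iii) excludes $T^*\le t_0+1$. Both bounds now follow from
\eqref{conv} with $T=t_0+1$.
\end{proof}

\section{Global existence and uniform moment estimate}\label{sec-wel}

We can now prove the main results.

\begin{tm}\label{tm-well}
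Assume \eqref{noise} with $\gamma<\frac12$, and let $\eta\in(\frac12,1)$. For
every $\mathcal F_0$-measurable $u_0$ with values in $E$, Eq.\ \eqref{sns} has
almost surely a unique solution $u=H+v$ on $[0,\infty)$. The approximations
$u^n$ converge to $u$ in $C([0,T];E)$ for every $T>0$, almost surely. The
solutions form a Markov process on $E$ with the Feller property.
\end{tm}

\begin{proof}
Letting $R\to\infty$ in Proposition \ref{prop-lim}, we see that for each
$t_0>0$ we have $T^*>t_0+1$ almost surely on $\{T^*>t_0\}$. By induction,
$T^*=\infty$ almost surely on this event. Since $T^*>0$, letting
$t_0\downarrow0$ gives $\PP(T^*=\infty)=1$. Uniqueness is part of Lemma
\ref{lm-loc}. Convergence follows from \eqref{conv} and Lemma \ref{lm-gauss}.

Each $u^n(t)$ is a measurable function of $u_0$ and of the increments of $W$
on $[0,t]$, and so the same is true of $u(t)$. By uniqueness, $u(s+\cdot)$ is
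the solution with initial datum $u(s)$ and shifted noise. This gives the Markov
property. If $x_j\to x$ in $E$, then Lemma \ref{lm-loc}(ii) gives
$u(t;x_j)\to u(t;x)$ almost surely. This gives the Feller property.
\end{proof}

\begin{rk}\label{rk-half}
No counterterm is needed. For every $t>0$,
\[
B(u^n,u^n)=\Pi\dv\big(\XX^n+G^n+v^n\otimes H^n+H^n\otimes v^n+v^n\otimes v^n\big)
\]
converges in $\CC^{-2}$. The exponent $\frac12$ is the natural limit for this
interpretation of the nonlinearity at fixed times. For $\sigma_k=|k|^\gamma$,
the variance of a Fourier coefficient of $\XX$ is governed by the series
$\sum_l|l|^{4\gamma-4}$, which diverges when $\gamma\ge\frac12$.
\end{rk}

\begin{tm}\label{tm-inv}
Under the assumptions of Theorem \ref{tm-well}, there is $\vartheta>0$ such
that the following hold.
\begin{enumerate}
\item[(i)] For every deterministic $u_0\in E$,
\[
\sup_{t\ge1}\E\exp\big(\|v\|_{\SSS([t,t+1])}^\vartheta\big)<\infty .
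\]
\item[(ii)] Eq.\ \eqref{sns} has an invariant probability measure on $E$. Every
invariant probability measure $\mu$ satisfies
\[
\int_E\exp\big(\|x\|_{H^{-1/2}}^\vartheta\big)\,\mu(dx)\le C .
\]
\end{enumerate}
\end{tm}

\begin{proof}
For $t_0>0$, put $\pi_j(R)=\PP(\|v(t_0+j)\|\ge R)$. Proposition
\ref{prop-lim}, applied at time $t_0+j$ with $2R$ in place of $R$, gives
\[
\pi_{j+1}(R)\le\pi_j(2R)+\exp(-(2R)^\theta).
\]
Increasing $R_0$ if necessary, we obtain by iteration
\begin{equation}\label{rec}
\pi_j(R)\le\pi_0(2^jR)+\exp(-R^\theta),\qquad j\ge0,\quad R\ge R_0 .
\end{equation}
Lemma \ref{lm-gauss} and Chebyshev's inequality also give
\begin{equation}\label{tail}
\PP(\Lambda_t^\infty>r)\le C\exp(-c\sqrt r),\qquad r>0 .
\end{equation}

To prove (i), take $t_0=1/R$ and $\delta'=\min(\frac1{2\ell},\frac14)$. The
quantity $D$ of Lemma \ref{lm-loc} is at most
$C(\|u_0\|_{\CC^{-\eta}}+\Lambda_0^\infty)$. Let $R$ be large, depending on
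$u_0$. On $\{D\le R^{\delta'}\}$ we have $T_0\ge1/R$ and
\[
\|v(t_0)\|\le CDR^{\eta/2}<R .
\]
By \eqref{tail}, $\pi_0(R)\le C\exp(-cR^{\delta'/2})$. Hence \eqref{rec} and
Proposition \ref{prop-lim} give, for all $j\ge0$,
\[
\PP\big(\|v\|_{\SSS([t_0+j,t_0+j+1])}>C_*R\big)
\le C\exp(-cR^{\delta'/2})+2\exp(-R^\theta).
\]
Every interval $[t,t+1]$ with $t\ge1$ is covered by two of these intervals.
This proves (i) for any $\vartheta<\min(\theta,\delta'/2)$.

For (ii), \eqref{bern} gives
$\|u\|_{\CC^{-1/2}}\lesssim\|v\|_{L^4}+\|H\|_{\CC^{-\kappa}}$. By (i) and
\eqref{tail}, the solution starting from zero satisfies
\[
\sup_{T\ge1}\frac1T\int_1^{T+1}\E\|u(t)\|_{\CC^{-1/2}}^4\,dt<\infty .
\]
The embedding $\CC^{-1/2}\subset\CC^{-\eta}$ is compact, so the time averaged
laws are tight on the separable Banach space $E$. By the Feller property and
the Krylov--Bogoliubov theorem \cite[Section 3.1]{DZ96}, any weak limit point
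of these laws as $T\to\infty$ is invariant.

Finally, let $\mu$ be invariant, and let $u_0$ have law $\mu$ and be
independent of $W$. For every $j$, the field $u(1+j)$ has law $\mu$, and
\[
\|u(1+j)\|_{H^{-1/2}}\le\|v(1+j)\|+C\Lambda^\infty_{1+j}.
\]
Since $\|v(1)\|<\infty$ almost surely, letting $j\to\infty$ in \eqref{rec} with
$t_0=1$ and using \eqref{tail} yields
\[
\mu\big(\|x\|_{H^{-1/2}}\ge2R\big)\le\exp(-R^\theta)+C\exp(-c\sqrt R),
\qquad R\ge R_0 .
\]
This proves the moment bound.
\end{proof}

\section{Conclusion}

We have proved global well-posedness and the existence of an invariant measure
for the two dimensional Navier--Stokes equation with noise that is less than
half a derivative rougher than space-time white noise, at any intensity.
Advecting the stochastic convolution by the solution removes the sweeping term
that stops the earlier energy estimates at white noise. The remaining feedback
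is sublinear, and the estimate closes as in \cite{CH19}. We have not treated
uniqueness of the invariant measure, or the additional force allowed in
\cite{HR24}. The rest of the subcritical range, $\frac12\le\gamma<1$, is not
covered by our argument. There the bound of Lemma \ref{lm-sub} is no longer
sublinear, and the nonlinearity has to be interpreted as a distribution in time
as well as in space.

\end{document}
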